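# Crystal surfaces in three and more dimensions: limit shapes and localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shlosman proposed that the typical shape of a Young diagram of any dimension is given by a Wulff-type construction. We prove this in every dimension. In particular, if $p_d(n)$ counts $d$-dimensional partitions, then $n^{-d/(d+1)}\log p_d(n)$ converges. We show that its limit tends to $e\log 2$ as $d\to\infty$.

We then study fluctuations, using a new infrared bound that needs reflection positivity through sites but no Gaussian domination. In every dimension $d\ge3$ it gives localization for stepped surfaces of symmetric slope, and for zero-slope height functions with any even convex potential. It also gives long-range order for proper 3-colourings of $\mathbb Z^3$. Finally, it gives tilted interface states for the Ising model on $\mathbb Z^4$ at all temperatures below the critical one.

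## 1. Results

"Decreasing" means nonincreasing in each coordinate. We write $[N]=\{1,\dots,N\}$, $\mathbf 1=(1,\dots,1)$ and $\mathbb O=(0,\infty)^d$.

### 1.1 The shape of a partition

A $d$-dimensional partition of $n$ is a decreasing function $\pi:\{1,2,\dots\}^d\to\{0,1,\dots\}$ with sum $|\pi|=n$. Let $p_d(n)$ be their number. Shlosman [Sh] proposed that a typical partition maximizes an entropy functional at fixed volume, and he constructed the maximizer geometrically. He stressed that the main difficulty is to prove that a limit shape exists.

Limit shapes were known for $d=1$ [V] and $d=2$ [CK, OR], where there are exact formulas. Variational principles on bounded domains are proved in [CKP, She], and by Lammers [La] for stepped surfaces of any dimension.

For $d\ge3$ it was known that $\log p_d(n)$ has order $n^{d/(d+1)}$ [BPA]. Explicit lower bounds are in [DPSTT, Y], and an upper bound uniform in $d$ is in [O]. The existence of a limiting constant is stated as open in [Y, Remark 2]. Simulations suggest the value $1.822$ for $d=3$ [DG].

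For $s\in[0,\infty)^d$, let $\Omega_N(s,\delta)$ be the set of decreasing $f:[N]^d\to\mathbb Z$ with $|f(x)+s\cdot x|\le\delta N$ for all $x$. Define
$$\sigma(s)=\lim_{\delta\downarrow0}\liminf_{N\to\infty}\frac{\log|\Omega_N(s,\delta)|}{N^d},\qquad \psi(y)=\sup_{s}\big(\sigma(s)-s\cdot y\big)\quad(y\in\mathbb O).$$
The region above the graph of $\psi$ is cut out by the half-spaces $s\cdot y+z\ge\sigma(s)$. This is Shlosman's construction, with entropy $\sigma(s)/\sqrt{1+|s|^2}$ per unit area.

For a lattice function $f$, put $f_L(y)=L^{-1}f(\lceil Ly\rceil)$.

**Theorem A.** For every $d\ge1$, the volume $v_d=\int_{\mathbb O}\psi$ is finite and positive, and the following hold.

1. $\displaystyle\lim_{n\to\infty}n^{-d/(d+1)}\log p_d(n)=\kappa_d:=(d+1)\,v_d^{1/(d+1)}$.
2. Let $\pi$ be a uniform $d$-dimensional partition of $n$, and let $L=(n/v_d)^{1/(d+1)}$. For every compact $K\subset\mathbb O$ and $\varepsilon>0$ there is $c>0$ such that, for large $n$,
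$$\mathbb P\Big(\sup_K|\pi_L-\psi|+\|\pi_L-\psi\|_{L^1(\mathbb O)}>\varepsilon\Big)\le \exp\big(-cn^{d/(d+1)}\big).$$
3. $\displaystyle\lim_{d\to\infty}\kappa_d=e\log2$.

### 1.2 Localization

Crystal surfaces of dimension at least three are expected never to be rough. We consider height functions $h_x\in S_x$ on a lattice $\mathbb L$ of rank $d$, with formal weight
$$\exp\Big(-\sum_{x,i}V(h_{x+e_i}-h_x)\Big)$$
with respect to Lebesgue or counting measure.

**Stepped surfaces.** Here $\mathbb L=\mathbb Z^{d+1}/\mathbb Z\mathbf 1$, with generators $e_1,\dots,e_{d+1}$, and $S_x=\sum_ix_i+(d+1)\mathbb Z$. The potential is $0$ on $[-d,1]$ and $\infty$ elsewhere. The map $h\mapsto\{x:\sum_i x_i\le h_x\}$ identifies admissible functions with the nonempty proper down-sets of $\mathbb Z^{d+1}$. These are the infinite Young diagrams, or zero-temperature Ising interfaces.

**Convex gradient models.** Here $\mathbb L=\mathbb Z^d$, and $V:\mathbb R\to[0,\infty]$ is even and convex, with $V(0)=0$ and $V(t)\to\infty$ as $t\to\infty$. We allow three choices of heights:

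- $S_x=\mathbb R$, with $V$ finite near $0$;
- $S_x=\mathbb Z$, with $V(1)<\infty$;
- $S_x=\sum_i x_i+2\mathbb Z$, with $V(1)<\infty$.

The hammock potential is $0$ on $[-1,1]$ and $\infty$ elsewhere. In the three cases it gives real Lipschitz functions, integer Lipschitz functions and graph homomorphisms $\mathbb Z^d\to\mathbb Z$.

Let $\mathbb L_0=\{x:S_x=S_0\}$, a subgroup of finite index.

**Theorem B.** Let $d\ge3$. Each model above has an $\mathbb L_0$-invariant Gibbs measure $\mu$ on height functions with $\sup_x\mu|h_x|<\infty$. If $\liminf_{|t|\to\infty}V(t)/t^2>0$, then also $\sup_x\mu(h_x^2)<\infty$.

For real heights, localization was known for uniformly convex potentials [BLL] and for several wider classes [BFL, MP, Se]. None of these contains the hammock potential, about which Brascamp, Lieb and Lebowitz asked in 1975.

For integer heights it was known at low temperature, and for potentials with special positivity properties [FP, BFL, EL]. For uniform Lipschitz functions and homomorphisms it was known in sufficiently high dimension [P, GKRS].

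Sheffield [She, §10.2.2] conjectured localization at all slopes for $d\ge3$. Adhikari, Gheissari and Peled [AGP] recently proved it when two coordinate directions have zero slope and low temperature. Theorem B proves it at zero slope for every even convex potential, at every temperature.

For homomorphisms we also obtain finite-volume bounds. Call $x\in\mathbb Z^d$ even if $\sum_i x_i$ is even.

**Theorem C.** Let $d\ge3$.

1. Let $\Lambda\subset\mathbb Z^d$ be finite, with outer boundary $\partial\Lambda$ consisting of even sites. A uniform homomorphism $h:\Lambda\cup\partial\Lambda\to\mathbb Z$ vanishing on $\partial\Lambda$ satisfies $\mathbb E h_x^2\le C$ for all $x$, where $C$ is an absolute constant.
2. Take a uniform proper 3-colouring of $\{|x|_1\le 2N\}$ with colour $0$ on $\{|x|_1=2N\}$. Its law converges as $N\to\infty$. In the limit, each even site has colour $0$ with probability strictly greater than $1/3$.

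Part 1 proves a conjecture recorded in [CPST]. Part 2 is the zero-temperature case of the ordering predicted by Kotecký [K]. Both were known only for sufficiently large $d$ [P, GKRS].

Finally, consider the nearest-neighbour Ising model at zero field, with pure phases $\mu^\pm$. Write $\tau_y\mu$ for the state $\mu$ seen from the site $y$.

**Theorem D.** Let $D\ge4$ and $\beta>\beta_c(\mathbb Z^D)$. Let $\nu\in\mathbb R^D$ be a unit vector with three zero coordinates, or with four coordinates of equal absolute value. There is a Gibbs state $\mu_\nu$ such that $\tau_y\mu_\nu\to\mu^\pm$ as $\nu\cdot y\to\pm\infty$. For $D\ge5$ there are uncountably many extremal Gibbs states.

Jiang and Lang [JL] recently proved that Dobrushin states in a coordinate direction are not translation invariant for these $D$ and $\beta$. Theorem D includes the direction $(1,1,1,1)$ in $\mathbb Z^4$, and irrational directions for $D\ge5$. The set of extremal states had been conjectured to be countable; see the introduction of [Ve].

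### 1.3 Method and scope

Theorems B–D rest on Theorem E in Section 4. The classical infrared bound [FSS] uses Gaussian domination, which requires a special form of interaction. Theorem E uses only reflection positivity through sites, which comes from the Markov property.

The spectral representation attached to one mirror is classical. Aizenman and Duminil-Copin [ADC, §5] combined it with diagonal mirrors to prove their sliding-scale infrared bound, and our argument is inspired by theirs. See also [Q] for a recent use of such mirrors. The new step is a two-sided comparison of the spectral measure with its averages along circles, iterated in three directions.

We do not compute $\kappa_3$, prove the existence of facets, or treat general slopes. Except in Theorem C, localization means the existence of an infinite-volume Gibbs measure on heights, as in [She, AGP]. Sections 2–3 are independent of Sections 4–7.

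## 2. The limit shape

Put $\Delta_if(x)=f(x)-f(x+e_i)$ and $\ell(t)=-\log(1-e^{-t})$. For a vector field $\xi$, let
$$Y_L(\xi,f)=L^{-d}\sum_{x,i}\xi_i(x/L)\,\Delta_if(x),$$
where the sum is over the edges in the domain of $f$. Summation by parts gives, for every partition,
$$L^dY_L(\mathrm{id},\pi)=d\,|\pi|/L. \tag{1}$$
Thus a weight on the volume is the same as a slowly varying weight on the increments.

### 2.1 Upper bounds

For continuous $b:[0,1]^d\to\mathbb O$, let
$$Z_N(b)=\sum_f e^{-N^dY_N(b,f)},$$
summed over decreasing $f:[N]^d\to\mathbb Z$ modulo additive constants. For continuous $b:\mathbb O\to\mathbb O$ equal to the identity outside a compact subset of $\mathbb O$, let
$$\Xi_L(b)=\sum_\pi e^{-L^dY_L(b,\pi)},$$
summed over partitions of all sizes.

**Lemma 1.** For constant $b\in\mathbb O$, the limit $\phi(b)=\lim_N N^{-d}\log Z_N(b)$ exists. It is convex and decreasing, and $0\le\phi(b)\le\ell(\max_i b_i)$. For variable $b$,
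$$\limsup_{M\to\infty}\frac{\log Z_M(b)}{M^d}\le\int_{[0,1]^d}\phi(b(y))\,dy,\qquad \limsup_{L\to\infty}\frac{\log\Xi_L(b)}{L^d}\le\int_{\mathbb O}\phi(b(y))\,dy .$$

*Proof.* All increments are nonnegative. So deleting edges gives an upper bound, provided the increments on the remaining edges determine the function. An edge with coefficient $t$, summed freely, contributes a factor $e^{\ell(t)}$.

For constant $b$, the function $\phi_N=N^{-d}\log Z_N$ is convex and decreasing. Keeping a spanning tree that contains all edges in direction $i$ gives
$$0\le\phi_N(b)\le\ell(b_i)+N^{-1}\ell(\min_j b_j).$$

Now pack $[M]^d$ with cubes of side $N$. Keep the edges inside the cubes, together with a spanning tree of the graph in which the cubes are contracted. This tree has at most $(M/N)^d+O(NM^{d-1})$ edges. On each cube, replace $b$ by its coordinatewise minimum. We obtain
$$\limsup_M M^{-d}\log Z_M(b)\le\int\phi_N(b(y))\,dy+C_bN^{-d}.$$
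For constant $b$, this shows that $\phi_N(b)$ converges. For variable $b$, bounded convergence gives the first inequality.

For the second, choose $R=[a,A]^d\subset\mathbb O$ whose interior contains the support of $b-\mathrm{id}$. Pack $LR$ with cubes of side $N$ and keep their internal edges. At each site outside the cubes, and at the maximal corner of each cube, keep the edge that increases a largest coordinate.

From any site one can follow kept edges to infinity, where $\pi=0$. Hence the kept increments determine $\pi$, and
$$\limsup_L L^{-d}\log\Xi_L(b)\le\int_R\phi_N(b(y))\,dy+C_{b,R}N^{-d}+\int_{\mathbb O\setminus R}\ell(\max_i y_i)\,dy.$$
The function $\ell(\max_i y_i)$ is integrable on $\mathbb O$. Let $N\to\infty$, and then $R\uparrow\mathbb O$. ∎

**Lemma 2.** Let $U$ be $(0,1)^d$ or $\mathbb O$, and let $u$ be decreasing and locally Lipschitz on $U$. For a sequence $L\to\infty$, let $f$ be a random decreasing function with $f_L$ defined on $U$. Suppose that, for every $\xi\in C_c(U;\mathbb R^d)$,
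$$\limsup_L L^{-d}\log\mathbb E\,e^{-tL^dY_L(\xi,f)}\le t\int\xi\cdot\nabla u+o(t)\qquad(t\downarrow0).$$
Then for every compact $K\subset U$ and $\varepsilon>0$ there is $c>0$ such that, for large $L$,
$$\mathbb P\big(\operatorname{osc}_K(f_L-u)>\varepsilon\big)\le e^{-cL^d}.$$

*Proof.* Apply Chernoff's inequality to $\pm\xi$. It shows that any fixed deviation of $Y_L(\xi,f)$ from $-\int\xi\cdot\nabla u$ has probability exponentially small in $L^d$.

Fix a countable family of test fields $\xi^j$ that determines vague convergence of $d$-tuples of nonnegative measures on $U$. It suffices to find $J$ such that, for $L\ge J$, the inequalities
$$\Big|Y_L(\xi^j,f)+\int\xi^j\cdot\nabla u\Big|\le 1/J\qquad(j\le J)$$
imply $\operatorname{osc}_K(f_L-u)\le\varepsilon$.

Suppose there is no such $J$, and take a sequence of counterexamples. The nonnegative measure $-\partial_if_L$ is obtained from $L^{-d}\sum_x\Delta_if(x)\delta_{x/L}$ by moving mass a distance $O(1/L)$. So along this sequence $\nabla f_L\to\nabla u$ as distributions. After subtracting constants, $f_L\to u$ as distributions.

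The value of a decreasing function at $y$ lies between its averages against bump functions supported just above and just below $y$. Hence the convergence is pointwise. By monotonicity and the continuity of $u$, it is locally uniform. This is a contradiction. ∎

### 2.2 Identifying the free energy

**Lemma 3.** We have $\phi=\psi$. Wherever $\psi$ is differentiable,
$$\sigma(-\nabla\psi(b))=\psi(b)-b\cdot\nabla\psi(b). \tag{2}$$

*Proof.* Fix $b\in\mathbb O$. Telescoping along lines shows that every $f\in\Omega_N(s,\delta)$ satisfies
$$Y_N(b,f)=b\cdot s+O(\delta)+o(1).$$
At most $2\delta N+1$ of these functions agree modulo constants. Therefore $\sigma(s)\le\phi(b)+b\cdot s$, and $0\le\psi\le\phi$.

Now let $\phi$ be differentiable at $b$, and put $s=-\nabla\phi(b)$. Sample $f$ on $[M]^d$ with the weights defining $Z_M(b)$. Lemma 1, applied to $b+t\xi$, verifies the hypothesis of Lemma 2 for $u(y)=-s\cdot y$.

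Fix $\theta,\delta>0$, and consider a central subcube of side $N=\lfloor(1-\theta)M\rfloor$. For large $M$, with probability at least $1/2$ the restriction of $f$ to this subcube lies in $\Omega_N(s,\delta)$, up to a translation and an additive constant. Sum out the remaining sites along a spanning forest rooted in the subcube. This gives
$$\tfrac12Z_M(b)\le|\Omega_N(s,\delta)|\exp\big(-N^d\,b\cdot s+O(\delta+\theta)M^d\big).$$
Let $M\to\infty$, then $\theta\to0$, then $\delta\to0$. We get $\sigma(s)\ge\phi(b)+b\cdot s$.

So the finite convex functions $\psi$ and $\phi$ agree on a dense set, and hence everywhere. The two inequalities for $\sigma(s)$ give (2). ∎

In particular $v_d<\infty$. Every function $-\sum_i x_i+\omega_x$ with $\omega_x\in\{0,1\}$ is decreasing, so $\sigma(\mathbf 1)\ge\log2$. It follows that $\psi(y)\ge(\log2-\sum_i y_i)_+$, and
$$v_d\ge\frac{(\log2)^{d+1}}{(d+1)!}. \tag{3}$$

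### 2.3 Lower bounds

The next lemma is a version of the usual patching argument [CKP, She].

**Lemma 4.** Let $u$ be decreasing and Lipschitz on a closed cube $R$, and let $\varepsilon>0$. As $L\to\infty$, the number of decreasing $f:LR\cap\mathbb Z^d\to\mathbb Z$ with $|f(x)-Lu(x/L)|\le\varepsilon L$ for all $x$ is at least
$$\exp\Big(L^d\int_R\sigma(-\nabla u)-o(L^d)\Big).$$

*Proof.* The function $\sigma$ is nonnegative and upper semicontinuous by its definition. It is locally bounded by Lemma 3.

Fix a small $\theta>0$ and put $\delta=\theta^2/10$. By Rademacher's theorem, Lebesgue's differentiation theorem and Vitali's covering theorem, there are finitely many disjoint cubes $R_j=y_j+[-r_j,r_j]^d\subset R$ with two properties:

- on $R_j$, the function $u$ is within $\delta r_j$ of its tangent plane at $y_j$;
- $\sum_j|R_j|\,\sigma(-\nabla u(y_j))\ge\int_R\sigma(-\nabla u)-\theta$.

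Shrink each $LR_j$ about its centre by the factor $1-\theta$, and take a largest lattice cube $B_j$ inside it. On each $B_j$, choose a decreasing integer function $g$ within $2\delta r_jL$ of $Lu(\cdot/L)$. By the definition of $\sigma$, the logarithm of the total number of choices is at least
$$(1-\theta)^dL^d\Big(\int_R\sigma(-\nabla u)-\theta\Big)-o(L^d).$$

Put $\tilde g(x)=g(x)-\lfloor\theta\sum_i x_i\rfloor$. Suppose that $x\le x'$, with $x\in B_j$, $x'\in B_k$ and $j\ne k$. Then $\sum_i(x_i'-x_i)\ge\theta(r_j+r_k)L$. So for large $L$,
$$\tilde g(x)-\tilde g(x')\ge(\theta^2-2\delta)(r_j+r_k)L-1\ge0 .$$
Thus $\tilde g$ is decreasing on $\bigcup_j B_j$. For small $\theta$ and large $L$, it is within $\theta L$ of the decreasing function $T(x)=Lu(x/L)-\theta\sum_i x_i$.

Let $f(x)$ be the maximum of $\lfloor T(x)-\theta L\rfloor$ and all the values $\tilde g(x')$ with $x'\ge x$. Then $f$ is decreasing, extends $\tilde g$, and is within $C_R\theta L$ of $Lu(\cdot/L)$. Different choices of $g$ give different $f$. Let $\theta\to0$. ∎

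### 2.4 Proof of Theorem A, parts 1 and 2

Write $v=v_d$ and $n=vL^{d+1}$. By (1) and Lemmas 1 and 3,
$$\log p_d(n)\le dn/L+\log\Xi_L(\mathrm{id})\le(d+1)vL^d+o(L^d).$$
This is the upper bound in part 1.

For the lower bound, apply Lemma 4 to $u=\psi+\varepsilon$ on $R=[a,A]^d\subset\mathbb O$. Turn each resulting $f\ge0$ into a partition by setting $\pi(x)=f(x\vee\lceil aL\rceil\mathbf 1)$ on $[1,AL]^d$, and $\pi=0$ elsewhere. Since $\psi$ is decreasing,
$$|\pi|\le(v+2\varepsilon A^d)L^{d+1}.$$
By (2), the logarithm of the number of these partitions is at least
$$L^d\int_R(\psi-y\cdot\nabla\psi)\,dy-o(L^d).$$

The function $\psi$ tends to zero at infinity, so Tonelli's theorem gives $\int_{\mathbb O}(-y_i\partial_i\psi)=v$ for each $i$. Hence the last integral tends to $(d+1)v$ as $R\uparrow\mathbb O$.

The sequence $p_d(n)$ is nondecreasing, because one can add $1$ to $\pi(\mathbf 1)$. So there are at most $(m+1)p_d(m)$ partitions of size at most $m$. Take $m=(v+2\varepsilon A^d)L^{d+1}$, and let $m\to\infty$, then $\varepsilon\to0$, then $R\uparrow\mathbb O$. This proves part 1.

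Now let $\pi$ be a uniform partition of $n=vL^{d+1}$. For $\xi\in C_c(\mathbb O;\mathbb R^d)$ and small $t$, identity (1) gives
$$\mathbb E\,e^{-tL^dY_L(\xi,\pi)}\le \frac{e^{dn/L}\,\Xi_L(\mathrm{id}+t\xi)}{p_d(n)} .$$
By part 1 and Lemma 1, the exponential rate of the right side at speed $L^d$ is at most
$$\int\big(\psi(y+t\xi(y))-\psi(y)\big)\,dy=t\int\xi\cdot\nabla\psi+o(t).$$
So Lemma 2 controls the oscillation of $\pi_L-\psi$ on every compact set.

Both $\pi_L$ and $\psi$ are nonnegative and decreasing, with integral $v$. Their values at $A\mathbf 1$ therefore lie in $[0,v/A^d]$. Adding this point to $K$, with $A$ large, turns the oscillation bound into a bound on $\sup_K|\pi_L-\psi|$.

Finally, $\|\pi_L-\psi\|_1=2\int(\psi-\pi_L)_+$. The $L^1$ bound follows by enlarging $K$ until it carries almost all of $\int\psi$. ∎

## 3. High dimensions: proof of Theorem A, part 3

We use a theorem of Falgas-Ravry, Räty and Tomon [FRT, Theorem 1.1]. Let $w(t,k)$ be the size of the largest level of the poset $[t]^k$. There is a sequence $\varepsilon_k\to0$ such that, for all $t\ge2$, this poset has at most $2^{(1+\varepsilon_k)w(t,k)}$ down-sets.

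We indicate the dimension by a subscript on $\sigma$ and $\psi$. For $k\ge2$, put
$$Q_k=\{(y,z)\in(0,\infty)^{k}:z<\psi_{k-1}(y)\},\qquad t_k=\sup\{t:t\mathbf 1\in Q_k\}.$$
The set $Q_k$ is an open down-set of the open orthant. Its complement in the orthant is convex, and $t_k\mathbf 1\notin Q_k$.

By part 2, rescaled diagrams converge in measure to $Q_k$. Their law is invariant under permutations of the $k$ coordinates. Two open down-sets that agree almost everywhere are equal, so $Q_k$ is also invariant under these permutations.

Cutting a cube into layers, as in Lemma 1, gives $\psi_d(b_1,\dots,b_d)\le\psi_{d-1}(b_1,\dots,b_{d-1})$. Together with symmetry, this shows that for $D\ge k$,
$$\text{any $k$ coordinates of a point of $Q_D$ form a point of $Q_k$.} \tag{4}$$

**Step 1: $\sigma$ is concave.** Suppose $s\pm q\ge0$. Apply Lemma 4 on the unit cube to
$$u_m(y)=-s\cdot y+m^{-1}\operatorname{dist}(m\,q\cdot y,2\mathbb Z),$$
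and let $m\to\infty$. This gives $2\sigma(s)\ge\sigma(s+q)+\sigma(s-q)$. Upper semicontinuity then gives concavity.

**Step 2: $kt_k\le\sigma_{k-1}(\mathbf 1)\le(1+\varepsilon_k)\log2$.** If a point of the orthant lies outside $Q_k$, then so does the average of its permutations. Its coordinates therefore sum to at least $kt_k$.

Let $b$ be a supergradient of $\sigma=\sigma_{k-1}$ at $\mathbf 1$. We have $b\ge0$, because $\sigma\ge0$. Also $\psi(b+\varepsilon\mathbf 1)\le\sigma(\mathbf 1)-b\cdot\mathbf 1$. So the point
$$\big(b+\varepsilon\mathbf 1,\ \sigma(\mathbf 1)-b\cdot\mathbf 1+\varepsilon\big)$$
lies outside $Q_k$. Letting $\varepsilon\to0$ gives the first inequality.

For the second, apply Lemma 4 on $[0,1]^{k-1}$ to $u(y)=\min\{1,(k/2-\sum_i y_i)_+\}$. Let $\omega$ be the volume of $\{0<u<1\}$, so that $w(t,k)\sim\omega t^{k-1}$ as $t\to\infty$. The lemma yields at least
$$\exp\big((\omega\,\sigma(\mathbf 1)-o(1))L^{k-1}\big)$$
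down-sets in a $k$-dimensional cube of side $(1+2\varepsilon)L+O(1)$. Compare this with [FRT] and let $\varepsilon\to0$.

**Step 3: the volume.** Fix $k$, and let $D=d+1>k$. We claim that every $y\in Q_D$ satisfies
$$\sum_i\min(y_i,t_k)\le kt_k.$$
If not, then $y\ge z+\varepsilon\mathbf 1$ for some $\varepsilon>0$ and some $z\in[0,t_k]^D$ with $\sum_i z_i=kt_k$. Such a $z$ is a convex combination of vectors $t_k\mathbf 1_S$ with $|S|=k$. By (4), every $t_k\mathbf 1_S+\varepsilon\mathbf 1$ lies outside $Q_D$. Convexity gives $z+\varepsilon\mathbf 1\notin Q_D$, and hence $y\notin Q_D$. This proves the claim.

By (4), fewer than $k$ coordinates of $y\in Q_D$ are at least $t_k$. So its $D-k$ smallest coordinates sum to at most $kt_k$, and the others form a point of $Q_k$. Therefore
$$v_d=|Q_D|\le\binom Dk\,|Q_k|\,\frac{(kt_k)^{D-k}}{(D-k)!}.$$
Stirling's formula and Step 2 give $\limsup_d\kappa_d\le e(1+\varepsilon_k)\log2$. Let $k\to\infty$. The matching lower bound follows from (3). ∎

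## 4. An infrared bound without Gaussian domination

Let $\Gamma=\{x\in\mathbb Z^3:x_1+x_2+x_3\text{ even}\}$ be the face-centred cubic lattice. Its twelve vectors of squared length $2$ are called *roots*. For a root $\alpha$, the reflection $r_\alpha x=x-(\alpha\cdot x)\alpha$ preserves $\Gamma$. These reflections generate a group that acts transitively on the roots.

Let $(X_x)_{x\in\Gamma}$ be a real, stationary, square-integrable field. Write
$$G(x)=\operatorname{Cov}(X_0,X_x)=\int_{\mathbb T}e^{ik\cdot x}\rho(dk),\qquad\mathbb T=\mathbb R^3/2\pi\Gamma^*,$$
and let $dk$ be the Haar probability measure on $\mathbb T$. Call the field *reflection positive* if, for every root $\alpha$:

- $G\circ r_\alpha=G$;
- the kernel $G(x-r_\alpha y)$ is positive semidefinite on $\{x\in\Gamma:\alpha\cdot x\ge0\}$.

In that case $\mathcal E=\mathbb E(X_0-X_\alpha)^2$ does not depend on the root $\alpha$.

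**Theorem E.** For every reflection positive field and every root $\alpha$,
$$\sin^2(k\cdot\alpha/2)\,\rho(dk)\le32\,\mathcal E\,dk.$$
If also $G(x)\to0$ as $x\to\infty$, then $\operatorname{Var}X_0\le C_0\,\mathcal E$, where $C_0$ is an absolute constant.

*Proof.* Put $w_\alpha(k)=\sin^2(k\cdot\alpha/2)$. Let $A_\alpha$ denote averaging over the circle of translations $k\mapsto k+t\alpha$, $0\le t\le2\pi$. Define the measure $m_\alpha=A_\alpha(w_\alpha\rho)$.

**Step 1: one mirror.** We prove the following inequalities between measures:
$$w_\alpha\rho\le2m_\alpha,\qquad m_\alpha\le2\rho. \tag{5}$$

Let $\Pi$ be the orthogonal projection onto $\alpha^\perp$. Choose a root $\beta$ with $\alpha\cdot\beta=1$. Then
$$\Gamma':=\Pi\Gamma\oplus\mathbb Z\tfrac\alpha2=\Gamma\sqcup(\Gamma+\Pi\beta).$$
Extend $G$ by zero to $\Gamma'$. The second coset is a translate of the first, parallel to the mirror. So the kernel $G(x-r_\alpha y)$ on $\{x\in\Gamma':\alpha\cdot x\ge0\}$ is a direct sum of two copies of the original kernel. It is therefore positive semidefinite.

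The spectral measure $\rho'$ of the extension is the symmetric lift of $\rho$ to a double cover of $\mathbb T$. It suffices to prove (5) for $\rho'$. The cover is a product torus with coordinates $(k_\perp,\theta)$, where $\theta=k\cdot\alpha/2\in\mathbb R/2\pi\mathbb Z$. In these coordinates $w_\alpha=\sin^2\theta$, and $A_\alpha$ averages over $\theta$.

For a trigonometric polynomial $u(k_\perp)=\sum_{p\in\Pi\Gamma}u_pe^{ik\cdot p}$, set
$$c_n=\int|u|^2e^{in\theta}\,d\rho'=\sum_{p,p'}u_p\overline{u_{p'}}\,G\big(p-p'+\tfrac n2\alpha\big).$$
This sequence is bounded, real and even. Reflection positivity shows that the Hankel matrix $(c_{m+n})_{m,n\ge0}$ is positive semidefinite. By Hamburger's theorem and boundedness,
$$c_n=\int_{[-1,1]}\lambda^{|n|}\,\eta(d\lambda)$$
for a finite positive measure $\eta$.

So the $\theta$-marginal of $|u|^2\rho'$ is a mixture of Poisson kernels
$$P_\lambda(\theta)=\frac{1-\lambda^2}{(\lambda-\cos\theta)^2+\sin^2\theta}\qquad(|\lambda|<1),$$
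taken with respect to $d\theta/2\pi$, and of point masses at $0$ and $\pi$.

The denominator of $P_\lambda$ lies between $\sin^2\theta$ and $4$. Hence
$$\sin^2\theta\,P_\lambda(\theta)\le1-\lambda^2\le4P_\lambda(\theta),\qquad \int\sin^2\theta\,P_\lambda(\theta)\,\frac{d\theta}{2\pi}=\frac{1-\lambda^2}{2}.$$
Thus each $P_\lambda$ satisfies both inequalities in (5). The point masses satisfy them too, since $\sin^2\theta$ vanishes at $0$ and $\pi$.

This proves (5) against test functions $|u(k_\perp)|^2g(\theta)$ with $g\ge0$ continuous. Finite sums of such functions are uniformly dense in the nonnegative continuous functions. So (5) holds.

**Step 2: three mirrors.** If $\alpha\cdot\beta=1$, then
$$w_\beta(k+t\alpha)=\tfrac12\big(1-\cos(k\cdot\beta+t)\big),$$
so $A_\alpha w_\beta=1/2$. The measure $m_\alpha$ is invariant under translations along $\alpha$. Using the two inequalities in (5) in turn, we get
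$$m_\alpha=2A_\alpha(w_\beta m_\alpha)\le4A_\alpha(w_\beta\rho)\le8A_\alpha m_\beta .$$

Choose linearly independent roots $\alpha,\beta,\gamma$ with $\alpha\cdot\beta=\beta\cdot\gamma=1$. For example, take $e_1+e_2$, $e_2+e_3$ and $e_1+e_3$; by symmetry, $\alpha$ can be any root. Then
$$w_\alpha\rho\le2m_\alpha\le16A_\alpha m_\beta\le128\,A_\alpha A_\beta A_\gamma(w_\gamma\rho).$$
The measure $A_\alpha A_\beta A_\gamma(w_\gamma\rho)$ is invariant under all translations of $\mathbb T$. Its total mass is $\int w_\gamma\,d\rho=\mathcal E/4$. This proves the first assertion.

Let $W$ be the average of the $w_\alpha$ over the roots. It vanishes only at $0\in\mathbb T$, and near $0$ it is comparable to $|k|^2$. If $G\to0$, then $\rho$ has no atom at $0$. Therefore
$$\operatorname{Var}X_0=\rho(\mathbb T)\le32\,\mathcal E\int_{\mathbb T}\frac{dk}{W(k)},$$
and the integral is finite in dimension three. ∎

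### Application to monotone systems

There are two isometric copies of $\Gamma$ that we use in $\mathbb Z^m$:
$$\{x\in\mathbb Z^3\times\{0\}:\textstyle\sum_i x_i\text{ even}\},\qquad\{x\in\mathbb Z^4\times\{0\}:\textstyle\sum_i x_i=0\}. \tag{6}$$
The second also embeds in $\mathbb Z^m/\mathbb Z\mathbf 1$, where $\alpha\cdot x$ remains well defined.

In each case $r_\alpha$ extends to an automorphism of the ambient lattice. An edge changes $\alpha\cdot x$ by at most one. So the mirror $\{\alpha\cdot x=0\}$, which $r_\alpha$ fixes pointwise, separates the lattice.

For a function $F$ of the spins, let $F_x$ be its translate by $x$.

**Proposition 5.** Consider a nearest-neighbour spin system on one of these lattices, with finite totally ordered spin sets. Assume that its weights are nonnegative, satisfy the FKG lattice condition, and allow the configuration in which every spin is maximal.

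Then the finite-volume measures with maximal boundary condition converge, along every exhaustion, to the same state $\mu$. This *maximal state* is invariant under all lattice symmetries of the system.

Suppose that these symmetries include the translations by $\Gamma$ and the reflections $r_\alpha$. Let $F$ be an increasing function of finitely many spins, all at sites orthogonal to $\Gamma$. Then
$$\operatorname{Var}_\mu F\le C_0\,\mu\big[(F-F_\alpha)^2\big]. \tag{7}$$

*Proof.* Holley's inequality holds for nonnegative weights, by the four functions theorem. So for $\Lambda'\subset\Lambda$ and any increasing $F$ supported in $\Lambda'$,
$$\mu_\Lambda(F\mid\text{spins outside }\Lambda')\le\mu_{\Lambda'}(F). \tag{8}$$
Thus $\mu_\Lambda$ decreases to a limit that does not depend on the exhaustion. The stated invariance follows.

We may assume that $F\ge0$. For $x\in\Gamma$ far from $\Lambda'$, the FKG inequality and (8) give
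$$\mu(F)^2\le\mu(FF_x)\le\mu_{\Lambda'}(F)\,\mu(F).$$
Hence $\operatorname{Cov}_\mu(F,F_x)\to0$.

Fix a root $\alpha$, and let $\Lambda$ be invariant under $r_\alpha$. Given the spins on the mirror, the two halves of $\Lambda$ are independent and their laws are mirror images. So for every real local function $H$ of the spins in $\{\alpha\cdot x\ge0\}$,
$$\mu_\Lambda(H\cdot r_\alpha H)=\mu_\Lambda\big[\mu_\Lambda(H\mid\text{mirror})^2\big]\ge0.$$
This inequality passes to $\mu$.

The assumption on the support of $F$ gives $r_\alpha F_y=F_{r_\alpha y}$. Taking $H=\sum_xc_x(F_x-\mu(F))$, summed over finitely many $x\in\Gamma$ with $\alpha\cdot x\ge0$, shows that $(F_x)_{x\in\Gamma}$ is reflection positive. Apply Theorem E. ∎

## 5. Proof of Theorem B

We use the first copy of $\Gamma$ in (6) for gradient models, and the second for stepped surfaces. In both cases $\Gamma\subset\mathbb L_0$, and the reflections preserve the model. Constants $C$ below do not depend on $n$.

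**Step 1: regularization.** Let $n$ be large. If $S_x=\mathbb R$, let $S_x^n=n^{-1}\mathbb Z$, and give each point mass $a_n=1/n$. Otherwise let $S^n_x=S_x$ and $a_n=1$. Restrict the heights to $|h_x|\le n^2$, and insert a factor $e^{-|h_x|/n}$ at each site.

Convexity of $V$ gives the FKG lattice condition, and the maximal configuration is allowed. Let $\mu_n$ be the maximal state from Proposition 5.

**Step 2: an a priori bound.** Let $Z_\Lambda$ be the partition function in a large box, with maximal boundary condition. We claim that
$$\liminf_{\Lambda\uparrow\mathbb L}|\Lambda|^{-1}\log Z_\Lambda\ge-C. \tag{9}$$

Put $T(x)=\big(n^2-n^{-1}\operatorname{dist}(x,\Lambda^c)\big)_+$, and let $h_x$ be the largest element of $S^n_x$ not exceeding $T(x)$. This configuration has the required boundary values. Its increments lie in:

- $\{1,-d\}$, for stepped surfaces;
- $[-1,1]$, for the other integer models;
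- $[-1/n,1/n]$, for real heights.

So every edge has finite energy. There are $o(|\Lambda|)$ sites of $\Lambda$ with $T>0$, and elsewhere the energy per site is bounded uniformly in $n$. This proves (9) for discrete heights.

For real heights, fix $\delta>0$ with $V(\delta)<\infty$, and let the heights at sites with $T=0$ vary freely in $[0,\delta]$. Each such site has total mass at least $\delta$, so (9) holds again.

For $g:\mathbb R\to[0,\infty)$, put
$$I_n(g)=a_n\sum_{t\in S^n_{e_1}}e^{g(t)-V(t)}.$$
Fix a direction $i$. The edges $(x,x+e_i)$ with $x\in\Lambda$ form a forest rooted outside $\Lambda$. Since $V\ge0$, we may drop all other edges to obtain
$$\mu_{n,\Lambda}\Big[\exp\sum_{x\in\Lambda}\big(|h_x|/n+g(h_{x+e_i}-h_x)\big)\Big]\le \frac{I_n(g)^{|\Lambda|}}{Z_\Lambda}.$$

Apply Jensen's inequality and let $\Lambda\uparrow\mathbb L$. Away from the boundary, local expectations approach those of $\mu_n$ uniformly, because convergence holds along every exhaustion. All terms are nonnegative and $\mathbb L_0$ has finite index. So for all $x$ and $i$,
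$$\mu_n\big[|h_x|/n+g(h_{x+e_i}-h_x)\big]\le C\big(1+\log^+I_n(g)\big). \tag{10}$$

Take $g=V/2$ where $V$ is finite. Since $V(t)\ge c|t|-C$ for some $c>0$, we get
$$\mu_n|h_x|\le Cn,\qquad\mu_n\big[V(h_{x+e_i}-h_x)\big]\le C,\qquad\mu_n|h_{x+e_i}-h_x|\le C. \tag{11}$$

**Step 3: tightness.** Apply (7) to $F=\mathbb 1\{h_0>t\}$ and integrate over $t\in\mathbb R$. If $h_0'$ is an independent copy of $h_0$, the result is
$$\tfrac12\,\mathbb E|h_0-h_0'|\le C_0\,\mu_n|h_0-h_\alpha|\le C.$$
So a median $m_n\in S_0^n$ of $h_0$ satisfies $\mu_n|h_0-m_n|\le C$. By (11), $|m_n|\le Cn$.

Subtracting $m_n$ preserves each set $S_x^n$. By invariance and (11), $\sup_x\mu_n|h_x-m_n|\le C$. Hence the laws of $h-m_n$ have a subsequential limit $\mu$. It is $\mathbb L_0$-invariant, and $\sup_x\mu|h_x|<\infty$.

If $V$ grows at least quadratically, then (11) bounds the second moments of the increments. Applying (7) to $F=h_0$, and then Fatou's lemma, gives $\sup_x\mu(h_x^2)<\infty$.

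**Step 4: the Gibbs property.** After the shift by $m_n$, the cutoffs are at distance at least $n^2-Cn$ from $0$. The single-site potential has Lipschitz constant $1/n$. By dominated convergence, both disappear from the conditional laws in any fixed finite set. For discrete heights, this proves that $\mu$ is a Gibbs measure.

For real heights, the conditional laws are given by ratios of Riemann sums. The function $e^{-V}$ decays exponentially and has at most two discontinuities. So these sums converge to the corresponding integrals, locally uniformly in the boundary values, and the integrals are continuous in those values.

It remains to check that the limiting normalizing constant is positive $\mu$-almost surely. This is clear if $V$ is finite everywhere. Otherwise, let $\pm R$ be the endpoints of $\{V<\infty\}$, and take
$$g(t)=K\,\mathbb 1\{|t|>R-e^{-K}\}.$$
Then $\limsup_nI_n(g)$ is bounded uniformly in $K$. By (10),
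$$\mu\big(|h_{x+e_i}-h_x|>R-e^{-K}\big)\le C/K.$$
So almost surely all increments lie in the open interval $(-R,R)$. Small changes of finitely many heights then keep the energy finite, and the normalizing constant is positive. ∎

## 6. Proof of Theorem C

**Part 1.** Let $\mu_{\Lambda,M}$ be the uniform measure on homomorphisms with zero boundary values and $|h|\le M$, where $2\le M\le\infty$. We first recall why $|h|$ is a monotone system, an observation of Benjamini, Häggström and Mossel [BHM].

The probability that $|h|=g$ is proportional to $2^{k(g)}$, where $k(g)$ is the number of components of $\{g>0\}$. Odd sites always belong to this set. Adding an even site merges the components of its neighbours, and the resulting drop in $k$ is smaller when the set is larger. Thus $k$ is supermodular, and the law of $|h|$ satisfies the FKG lattice condition.

Let $\Lambda'\subset\Lambda$ be domains with even boundaries. Given any values of $|h|$ outside $\Lambda'$, its law inside therefore dominates its law under $\mu_{\Lambda',M}$. This is (8) with the order reversed.

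For $M<\infty$, the proof of Proposition 5 now applies to $|h|$. Its law increases to a limit that is invariant under even translations, and its correlations decay. Reflection positivity follows from the Markov property of $h$ in $\ell^1$-balls. Since $|h_0-h_\alpha|\le2$, the limit satisfies
$$\operatorname{Var}|h_0|\le4C_0. \tag{12}$$

We must also bound the mean. Let $j\ge0$. On the event $h_0=2j+2$, take the component of $\{h\ne2j+1\}$ containing $0$, and reflect its heights about the level $2j+1$. This map is injective, and it respects the boundary values and the cutoff. Hence
$$\mathbb P(h_0=2j+2)\le\mathbb P(h_0=2j).$$
By symmetry, $\mathbb P(|h_0|=2j)\le1/j$ for $j\ge1$. This bound passes to the limit.

Put $m=\mathbb E|h_0|$ in the limit, and $r=\sqrt{8C_0}$. By (12), the interval $[m-r,m+r]$ has probability at least $1/2$. It contains at most $r+1$ even integers. If $m>r$, each of them has probability at most $2/(m-r)$. Hence $m\le5r+4$.

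So $\mathbb Eh_0^2$ is bounded by an absolute constant. By monotonicity, the same bound holds under every $\mu_{\Lambda,M}$. For fixed $\Lambda$, the cutoff has no effect once $M$ is large. Other even sites are handled by translation, and each odd site has an even neighbour. This proves part 1.

**Part 2.** Reduction modulo $3$ is a bijection from zero-boundary homomorphisms on the ball to the colourings in the statement. To invert it, extend a colouring outside the ball by $0$ on even sites and $1$ on odd sites, and lift it to a homomorphism of $\mathbb Z^d$.

By [CPST, Theorem 1.1], tightness of $h_0$ implies that the zero-boundary measures on these balls converge to a Gibbs measure $\mu$ invariant under even translations. Part 1 gives this tightness, and also $\mu(h_0^2)<\infty$.

By the ergodic theorem, the averages of $h_x$ and $h_x^2$ over the even sites of large boxes converge $\mu$-almost surely. The conditional domination above, with $M=\infty$, shows that the correlations of $\min(h_x^2,K)$ decay for each $K$. So the limiting average of $h_x^2$ is the constant $\mu(h_0^2)$.

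It follows that $t=h_0$ solves the equation
$$\lim\operatorname{avg}_{x\text{ even}}\,(h_x-h_0+t)^2=\mu(h_0^2).$$
This is a monic quadratic equation whose coefficients depend only on the increments of $h$. Therefore
$$\text{given the increments of $h$, the height $h_0$ takes at most two values.} \tag{13}$$

Let $\chi=h\bmod3$. In the ball, swap the colours $0$ and $1$ on every component of $\{\chi\in\{0,1\}\}$ that does not meet the boundary. This involution preserves the uniform measure. On components that meet the boundary, all even sites have colour $0$. So for even $x$,
$$\mathbb P(\chi_x=0)-\mathbb P(\chi_x=1)=\mathbb P(x\text{ is joined to the boundary in colours }0,1).$$
Colours $1$ and $2$ are symmetric, so $\mu(\chi_x=0)\ge1/3$.

Suppose that equality holds at one even site, and hence at all of them. Then the probability of being joined to the boundary tends to zero at each fixed even site. The same follows at each fixed odd site, by considering its neighbours.

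So the limiting colouring is invariant under swapping $0$ and $1$ everywhere. It is also invariant under swapping $1$ and $2$, and hence under $\chi\mapsto\chi+1$.

The increments of $h$ are determined by the colour differences, which this last map preserves. So given the increments, $h_0$ is uniform modulo $3$. This contradicts (13). ∎

## 7. Proof of Theorem D

We use two known facts about the Ising model.

- In a nonzero uniform field the Gibbs state is unique, and its magnetization has the sign of the field [FV, Chapter 3].
- For $\beta>\beta_c$, every translation-invariant zero-field Gibbs state is a mixture of $\mu^+$ and $\mu^-$ [Bo].

The idea of combining the second fact with a variance bound for long columns of spins is due to Jiang and Lang [JL]. We denote the spins by $\omega_x$, and put $m^*=\mu^+(\omega_0)>0$.

After a lattice symmetry, $\nu$ is orthogonal to one of the copies of $\Gamma$ in (6). Let $\mu_\varepsilon$ be the maximal state for the field that equals $\varepsilon$ on $\{\nu\cdot x\ge0\}$ and $-\varepsilon$ elsewhere. Every translate of this field is invariant under $\Gamma$ and the reflections. So every translate of $\mu_\varepsilon$ satisfies (7).

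By monotonicity in the field, $\tau_y\mu_\varepsilon$ is stochastically increasing in $\nu\cdot y$. Its limits as $\nu\cdot y\to\pm\infty$ are the Gibbs states in the uniform fields $\pm\varepsilon$. Hence $\mu_\varepsilon(\omega_y)$ changes sign at some finite value of $\nu\cdot y$.

Translate $\mu_\varepsilon$ so that this value lies in $[-1,1]$. Let $\mu_\nu$ be a subsequential limit of these translates as $\varepsilon\to0$. It is a zero-field Gibbs state with three properties:

- all its translates satisfy (7);
- $\tau_y\mu_\nu$ is stochastically increasing in $\nu\cdot y$;
- $\pm\mu_\nu(\omega_y)\ge0$ whenever $\pm\,\nu\cdot y>1$.

By monotonicity, $\tau_y\mu_\nu$ converges as $\nu\cdot y\to+\infty$. The limit is a translation-invariant Gibbs state, so it equals $p\mu^++(1-p)\mu^-$ for some $p$. It satisfies (7), and the third property gives $p\ge1/2$.

Choose a nonzero $z\in\mathbb Z^D$ orthogonal to $\Gamma$, and apply (7) to $F=N^{-1}\sum_{j=1}^N\omega_{jz}$. The states $\mu^\pm$ are mixing. So as $N\to\infty$, the left side of (7) tends to $4p(1-p)(m^*)^2$ and the right side tends to $0$. Thus $p=1$. The same argument shows that the limit as $\nu\cdot y\to-\infty$ is $\mu^-$.

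For distinct admissible $\nu$ and $\nu'$, choose $z\in\mathbb Z^D$ with $\nu\cdot z>0>\nu'\cdot z$. Couple $\mu_\nu$ monotonically with $\mu^+$. The probability of disagreement at $jz$ tends to zero as $j\to\infty$. Hence $N^{-1}\sum_{j=1}^N\omega_{jz}\to m^*$ in probability under $\mu_\nu$. In the same way, it tends to $-m^*$ under $\mu_{\nu'}$. The two states are therefore mutually singular.

For $D\ge5$ there are uncountably many admissible $\nu$. If there were only countably many extremal states, two of the $\mu_\nu$ would give positive weight to the same one. This contradicts their mutual singularity. ∎

## References

[ADC] M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, *Ann. of Math.* 194 (2021).

[AGP] A. Adhikari, R. Gheissari, R. Peled, On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces, arXiv:2609.01499.

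[BFL] J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, Surface tension, percolation, and roughening, *J. Stat. Phys.* 29 (1982).

[BHM] I. Benjamini, O. Häggström, E. Mossel, On random graph homomorphisms into $\mathbb Z$, *J. Combin. Theory Ser. B* 78 (2000).

[BLL] H. J. Brascamp, E. H. Lieb, J. L. Lebowitz, The statistical mechanics of anharmonic lattices, *Bull. Int. Statist. Inst.* 46 (1975).

[Bo] T. Bodineau, Translation invariant Gibbs states for the Ising model, *Probab. Theory Related Fields* 135 (2006).

[BPA] D. P. Bhatia, M. A. Prasad, D. Arora, Asymptotic results for the number of multidimensional partitions of an integer and directed compact lattice animals, *J. Phys. A* 30 (1997).

[CK] R. Cerf, R. Kenyon, The low-temperature expansion of the Wulff crystal in the 3D Ising model, *Comm. Math. Phys.* 222 (2001).

[CKP] H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, *J. Amer. Math. Soc.* 14 (2001).

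[CPST] N. Chandgotia, R. Peled, S. Sheffield, M. Tassy, Delocalization of uniform graph homomorphisms from $\mathbb Z^2$ to $\mathbb Z$, arXiv:1810.10124.

[DG] N. Destainville, S. Govindarajan, Estimating the asymptotics of solid partitions, arXiv:1406.5605.

[DPSTT] F. Dai, A. Prymak, A. Shadrin, V. Temlyakov, S. Tikhonov, On the cardinality of lower sets and universal discretization, *J. Complexity* 76 (2023).

[EL] D. van Engelenburg, M. Lis, On the duality between height functions and continuous spin models, preprint (2023).

[FP] J. Fröhlich, Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, *Comm. Math. Phys.* 59 (1978).

[FRT] V. Falgas-Ravry, E. Räty, I. Tomon, Dedekind's problem in the hypergrid, arXiv:2310.12946.

[FSS] J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).

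[FV] S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.

[GKRS] D. Galvin, J. Kahn, D. Randall, G. Sorkin, Phase coexistence and torpid mixing in the 3-coloring model on $\mathbb Z^d$, *SIAM J. Discrete Math.* 29 (2015).

[JL] J. Jiang, S. Lang, No roughening transition for the Ising model on $\mathbb Z^d$ with $d\ge4$, arXiv:2611.27805.

[K] R. Kotecký, Long-range order for antiferromagnetic Potts models, *Phys. Rev. B* 31 (1985).

[La] P. Lammers, A generalisation of the honeycomb dimer model to higher dimensions, *Ann. Probab.* 49 (2021).

[MP] A. Magazinov, R. Peled, Concentration inequalities for log-concave distributions with applications to random surface fluctuations, *Ann. Probab.* 50 (2022).

[O] K. Oganesyan, Bounds for the number of multidimensional partitions, *European J. Combin.* (2024).

[OR] A. Okounkov, N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, *J. Amer. Math. Soc.* 16 (2003).

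[P] R. Peled, High-dimensional Lipschitz functions are typically flat, *Ann. Probab.* 45 (2017).

[Q] Z. Qiu, Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$, arXiv:2611.35889.

[Se] M. Sellke, Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality, preprint (2024).

[Sh] S. Shlosman, Geometric variational problems of statistical mechanics and of combinatorics, *J. Math. Phys.* 41 (2000).

[She] S. Sheffield, *Random Surfaces*, Astérisque 304 (2005).

[V] A. Vershik, Statistical mechanics of combinatorial partitions, and their limit configurations, *Funct. Anal. Appl.* 30 (1996).

[Ve] J. Vereecke, Uncountably many extremal Series–Sinai states for the Ising model on Lobachevsky lattices, arXiv:2607.08632.

[Y] D. Yeliussizov, Bounds on the number of higher-dimensional partitions, arXiv:2302.04799.
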